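\documentclass[a4paper,oneside]{amsart}
\usepackage{amssymb,mathrsfs}
\theoremstyle{plain}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[proposition]{Remark}
\numberwithin{equation}{section}
\newcommand{\RR}{\mathbb R}\newcommand{\ZZ}{\mathbb Z}
\newcommand{\NN}{\mathbb N}\newcommand{\QQ}{\mathbb Q}
\newcommand{\BB}{\mathbb B}\newcommand{\EE}{\mathbb E}
\newcommand{\cP}{\mathcal P}\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}\newcommand{\cV}{\mathcal V}
\newcommand{\cG}{\mathcal G}\newcommand{\cD}{\mathcal D}
\newcommand{\cT}{\mathcal T}\newcommand{\cK}{\mathcal K}
\newcommand{\bg}{\mathbf g}\newcommand{\bP}{\mathbf P}
\newcommand{\fn}{\mathfrak n}\newcommand{\fm}{\mathfrak m}
\newcommand{\one}{\mathbf 1}\newcommand{\eps}{\varepsilon}
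\newcommand{\supp}{\operatorname{supp}}

\title[Discrete operators of Radon type at the endpoints]
{Discrete operators of Radon type:\\ Variational estimates at the endpoints}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove an $L\log L$ inequality for the $r$-variations, $r>2$, of discrete
averaging operators and truncated singular integrals of Radon type. In
particular, polynomial ergodic averages converge almost everywhere for
functions in $L\log L$. We also bound the $\ell^p$ norm of the $r$-variation
by $C_p\big(\log(e+\frac1{r-2})\big)^{1/2}$ for all $p\in(1,\infty)$, with
$C_p\lesssim(p-1)^{-1}$ for $p\le2$. Both rates are optimal. The same results
hold for the weak $2$-variation.
\end{abstract}

\maketitle

\section{Introduction}

This paper studies the $r$-variations of discrete Radon operators at the two
ends of their range of boundedness, $p\to1$ and $r\to2$, and the consequences
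for pointwise ergodic theory.

Let $\cP=(\cP_1,\dots,\cP_{d_0}):\ZZ^k\to\ZZ^{d_0}$ be a polynomial mapping of
degree at most $N_0$, with integer coefficients and $\cP(0)=0$. Write $B_t$ for
the closed Euclidean ball of radius $t$ about the origin of $\RR^k$, and
$\BB_t=B_t\cap\ZZ^k$. For $t\ge1$ put
\[
M_t^{\cP}f(x)=|\BB_t|^{-1}\sum_{y\in\BB_t}f(x-\cP(y)),\qquad
T_t^{\cP}f(x)=\sum_{y\in\BB_t\setminus\{0\}}f(x-\cP(y))K(y).
\]
Here $K\in\mathcal C^1(\RR^k\setminus\{0\})$ satisfies
$|y|^k|K(y)|+|y|^{k+1}|\nabla K(y)|\le1$ for $|y|\ge1$, and has integral zero
over every annulus $B_{t'}\setminus B_t$.

For a family $(a_t)$ of complex numbers, the $r$-variation and the weak
$2$-variation are
\[
V_r(a_t)=\sup\Big(\sum_{i=1}^n|a_{t_i}-a_{t_{i-1}}|^r\Big)^{1/r},\qquad
V_{2,\infty}(a_t)=\sup\,n^{-1/2}\sum_{i=1}^n|a_{t_i}-a_{t_{i-1}}|,
\]
with the suprema taken over all $n$ and all $t_0<\dots<t_n$. If $N_\lambda$
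counts the $\lambda$-jumps of $(a_t)$, then
$\sup_\lambda\lambda N_\lambda^{1/2}\le V_{2,\infty}$. Throughout,
$(\cV,\Lambda)$ denotes any one of the pairs
\[
(V_{2,\infty},1)\qquad\text{or}\qquad(V_r,\Lambda_r),\quad r\in(2,\infty),
\qquad\text{where }\Lambda_r=\Big(\log\Big(e+\frac1{r-2}\Big)\Big)^{1/2}.
\]
Let $\Phi(u)=\min\{u,u^2\}$. Our main results are the following.

\begin{maintheorem}\label{thm:A}
Let $\cR_t$ be $M_t^{\cP}$ or $T_t^{\cP}$. There is a constant $C=C(k,N_0)$
such that for all $f:\ZZ^{d_0}\to\mathbb C$
\begin{equation}\label{eq:A}
\sum_x\Phi\big(\Lambda^{-1}\cV(\cR_tf(x):t\ge1)\big)
\le C\sum_x|f(x)|\log(1+|f(x)|).
\end{equation}
\end{maintheorem}

\begin{maintheorem}\label{thm:B}
For every $p\in(1,\infty)$ there is $C_p=C_p(k,N_0)$ such that
\begin{equation}\label{eq:B}
\|\cV(\cR_tf:t\ge1)\|_{\ell^p}\le C_p\Lambda\|f\|_{\ell^p}.
\end{equation}
For $p\in(1,2]$ one can take $C_p=C(k,N_0)/(p-1)$.
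\end{maintheorem}

Let $S_1,\dots,S_{d_0}$ be commuting invertible measure preserving
transformations of a $\sigma$-finite space $(X,\mu)$. The ergodic versions of
$M_t^{\cP}$ and $T_t^{\cP}$ are obtained by replacing $f(x-\cP(y))$ with
$f(S_1^{\cP_1(y)}\cdots S_{d_0}^{\cP_{d_0}(y)}x)$.

\begin{maintheorem}\label{thm:C}
Inequalities \eqref{eq:A} and \eqref{eq:B} hold on $(X,\mu)$ for the ergodic
operators. In particular, if $\int_X|f|\log(1+|f|)\,d\mu<\infty$, then the
polynomial ergodic averages and the truncated ergodic singular integrals of $f$
converge $\mu$-almost everywhere as $t\to\infty$.
\end{maintheorem}

Thus $N^{-1}\sum_{n\le N}f(S^{n^2}x)$ converges almost everywhere for every
$f\in L\log L$. None of the three rates in Theorems \ref{thm:A} and
\ref{thm:B} can be improved.

\begin{proposition}\label{prop:sharp}
Let $\cP\ne0$ and $\cR_t=M_t^{\cP}$. The best constant in
$\|V_r(\cR_tf)\|_{\ell^p}\le C\|f\|_{\ell^p}$ is $\gtrsim_{\cP}(p-1)^{-1}$ for
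$p\le2$, and it is $\gtrsim_p\Lambda_r$ for every $p$. In \eqref{eq:A} the
function $u\log(1+u)$ cannot be replaced by one which is $o(u\log u)$ as
$u\to\infty$.
\end{proposition}

Pointwise convergence of polynomial averages on $L^p$, $p>1$, is due to
Bourgain \cite{Bou}, and the $\ell^p$ theory of singular Radon transforms to
Ionescu and Wainger \cite{IW}. Mirek, Stein and Trojan \cite{MST} proved
\begin{equation}\label{eq:MST}
\|V_r(\cR_tf:t\ge1)\|_{\ell^p}\le C_p\frac r{r-2}\|f\|_{\ell^p},
\qquad p\in(1,\infty),\ r\in(2,\infty).
\end{equation}
Mirek, Stein and Zorin-Kranich \cite{MSZ} then bounded
$\sup_\lambda\|\lambda N_\lambda^{1/2}\|_{\ell^p}$, for a wider class of
kernels. Theorem \ref{thm:B} moves this supremum inside the norm. For
martingales, Zorin-Kranich \cite{ZK} obtained the growth $(r/(r-2))^{1/2}$. He
observed that a result of Qian \cite{Qi} rules out anything slower than
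$\Lambda_r$, and that Taylor's theorem \cite{Tay} suggests this rate.

At $p=1$ convergence fails for the squares, by Buczolich and Mauldin \cite{BM},
and for all higher powers, by LaVictoire \cite{LV}. Logarithmic Orlicz
estimates are known for averages along the primes \cite{Tr,LMR}. The closest
result for a sequence of polynomial growth is that of Mousavi \cite{Mou}. Using
Tao's quantitative form \cite{Tao} of the Ionescu--Wainger theorem, he bounds
the maximal function along prime squares by
$\exp\big(\frac C{p-1}\log\frac e{p-1}\big)$ and deduces convergence in an
Orlicz class. We know of no earlier bound for the squares that is polynomial in
$(p-1)^{-1}$.

Let us outline the proof of Theorem \ref{thm:A}. Suppose that
$0\le f\le e^\ell$. The first $O(\ell)$ dyadic scales are estimated trivially
in $\ell^1$. At the other scales the circle method replaces $\cR_t$ with the
tensor product of a continuous Radon transform and a convolution on
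$\widehat\ZZ^d$. We do not apply the Ionescu--Wainger theorem to this model.
Instead, a stopping time of depth $O(\ell)$ cuts $f$ into pieces, each of which
is \emph{spread} over an arithmetic progression inside a box. On such a piece
the primes $p>\ell^{5/4}$ have little effect, by a high moment estimate. The
product of the smaller primes is too large for us to fix a residue class modulo
all of them. We therefore compare the piece with a product measure, which the
stopping time selects by a variational principle. This gives a weighted
$\ell^2$ estimate for the piece, and hence an $\ell^1$ estimate with no loss.

Several ingredients have a history. Splitting the scales into a
Rademacher--Menshov range and a periodic range follows \cite{MST}, with a
sampling principle in the spirit of \cite{MSW}. The comparison with dyadic
martingales follows \cite{JSW}. Spread decompositions come from extremal
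combinatorics \cite{ALWZ,KZ}, and decompositions into nearly product measures
appear in \cite{El,Au}. Lemma \ref{lem:tail} is a relative of the level-$d$
inequalities of Keller, Lifshitz and Marcus \cite{KLM} and of their arithmetic
form due to Green and Sawhney \cite{GS}.

Sections \ref{sec:2} and \ref{sec:3} contain the tools from probability and the
circle method. Spread measures are studied in Section \ref{sec:4}, and the
weighted estimate is proved in Section \ref{sec:5}. The stopping time is in
Section \ref{sec:6}. The theorems are deduced in Section \ref{sec:7}, and
Proposition \ref{prop:sharp} in Section \ref{sec:8}.

\begin{remark}
We do not decide whether convergence alone persists in an Orlicz class strictly
between $L\log L$ and $L^1$. The factors $(p-1)^{-1}$ and $\Lambda_r$ are shown
to be optimal separately, and we make no claim about $C_p$ as $p\to\infty$.
\end{remark}

\subsection{Notation}
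Constants, including those implied by $\lesssim$, depend only on $k$ and $N_0$
unless a subscript says otherwise. We put $e(u)=e^{2\pi iu}$. In Sections
\ref{sec:3}--\ref{sec:6} the letter $p$ denotes a prime, $v_p$ is the $p$-adic
valuation, and $\omega(q)$ is the number of primes dividing $q$. We freely use
$C^{\omega(q)}\lesssim_{C,\eta}q^\eta$ for $\eta>0$. The letters $R,R'$ denote
powers of two, and $q\sim R$ means $R/2<q\le R$.

\section{Preliminaries}\label{sec:2}

\subsection{Variational norms}
Each $\cV$ is a seminorm with $\cV\le V_2\le V_1$, and it is subadditive over
adjacent closed intervals of time. Subtracting a step function shows that for
$t_0<\dots<t_n$
\begin{equation}\label{eq:longshort}
\cV(a_t:t\in[t_0,t_n])\lesssim\cV(a_{t_i}:0\le i\le n)
+\Big(\sum_iV_2(a_t:t\in[t_i,t_{i+1}])^2\Big)^{1/2}.
\end{equation}
We also use the Rademacher--Menshov inequality \cite[Lemma 2.1]{MST}:
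\begin{equation}\label{eq:RM}
V_2(a_j:0\le j\le2^n)\le\sqrt2\sum_{i=0}^n
\Big(\sum_{0\le j<2^{n-i}}|a_{(j+1)2^i}-a_{j2^i}|^2\Big)^{1/2}.
\end{equation}

\begin{lemma}\label{lem:lep}
Let $p\in[2,\infty)$. Every martingale $(M_n)_{0\le n\le N}$ with $M_0=0$ on a
$\sigma$-finite filtered space satisfies
$\|\cV(M_n)\|_p\lesssim_p\Lambda\|M_N\|_p$.
\end{lemma}

\begin{proof}
Let $\mathsf W$ be a Brownian motion. We first show that the seminorm
$\sup_{(\cV,\Lambda)}\Lambda^{-1}\cV(\mathsf W_t:t\in[0,1])$ is almost surely
finite. Put $\psi(u)=u^2/\log(e+\log^+(1/u))$. By Taylor's theorem \cite{Tay},
almost surely the sums $\sum\psi(|\mathsf W_{t_i}-\mathsf W_{t_{i-1}}|)$ are
bounded over all partitions of $[0,1]$. Since
$u^r\le2\Lambda_r^2\max\{1,u\}^{r-2}\psi(u)$, this settles $V_r$. For
$V_{2,\infty}$, count the successive displacements of $\mathsf W$ by $2^{-m}$
before time $1$. Their durations are independent with mean $4^{-m}$, so by
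Chernoff's bound and the Borel--Cantelli lemma there are almost surely $O(4^m)$
of them, uniformly in $m\in\ZZ$. Hence the $i$-th largest increment in any
partition is $O(i^{-1/2})$, as required. By Fernique's theorem the seminorm has
finite moments of all orders.

We may assume that $M$ is real and lives on a probability space. By Skorokhod's
embedding it has the law of $(\mathsf W_{\tau_n})$ for increasing stopping
times $\tau_n\le\tau=\tau_N$, with $\mathsf W_{t\wedge\tau}$ uniformly
integrable. The Burkholder--Davis--Gundy and Doob inequalities give
$\|\tau^{1/2}\|_p\lesssim_p\|M_N\|_p$. Now
\[
\cV(\mathsf W_t:t\in[0,\tau])\le\sum_{n\in\ZZ}\xi_n,\qquad
\xi_n=\one_{\tau>2^n}\cV(\mathsf W_t:t\in[2^n,2^{n+1}]).
\]
Let $\xi_n'$ be the conditional expectation of $\xi_n$ given the past at time
$2^n$. Burkholder's inequality for nonnegative adapted sums \cite{Bur},
independence of increments and scaling yield
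\[
\EE\Big(\sum\xi_n\Big)^p\lesssim_p\EE\Big(\sum\xi_n'\Big)^p+\sum\EE\xi_n^p
\lesssim_p\Lambda^p\,\EE\tau^{p/2}.\qedhere
\]
\end{proof}

\subsection{Lifting}\label{sec:lift}
Let $\Gamma=\{\gamma\in\NN_0^k:0<|\gamma|\le N_0\}$, $d=|\Gamma|$, and let
$\cQ(y)=(y^\gamma)_{\gamma\in\Gamma}$ be the canonical mapping. Write
$t^Ax=(t^{|\gamma|}x_\gamma)_{\gamma\in\Gamma}$. If
$\cP_j(y)=\sum_\gamma c_j^\gamma y^\gamma$, then the ergodic operators of $\cP$
are those of $\cQ$ for the transformations $\prod_jS_j^{c_j^\gamma}$,
$\gamma\in\Gamma$. By Calder\'on's transference principle \cite{Cal},
inequalities \eqref{eq:A} and \eqref{eq:B} for $\cQ$ on $\ZZ^d$ therefore imply
them for $\cP$ on every $(X,\mu)$, including $\ZZ^{d_0}$. A family of finite
$r$-variation converges, so Theorem \ref{thm:C} follows too.

From now on $\cP=\cQ$. By Fatou's lemma we may assume that $f$ is finitely
supported and that $t\le2^{j_\infty+1}$, provided that no bound depends on
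$j_\infty$.

\section{Further tools}\label{sec:3}

In this section $\delta\in(0,1)$ is a small constant, which we decrease
finitely many times. Afterwards it is fixed.

\subsection{Gaussian sums and sampling}
Let $Y=\widehat\ZZ^d=\prod_p\ZZ_p^d$ with its Haar probability measure, and
regard $\ZZ^d$ as a subgroup of $Y$. The characters of $Y$ are
$e_\theta(y)=e(\theta\cdot y)$, $\theta\in(\QQ/\ZZ)^d$. A function on $Y$ has
\emph{height} at most $H$ if it is a linear combination of characters of order
at most $H$. We identify functions with the measures of which they are
densities. For a finite set $\Theta$ of frequencies, $\bP_\Theta$ is the
corresponding Fourier projection.

Let $\cG$ be convolution on $Y$ with the law of $\cQ(n)$, where $n$ is uniform
in $\widehat\ZZ^k$. Its multiplier is the Gaussian sum
$G(\theta)=\int e(-\theta\cdot\cQ(n))\,dn$, and by \cite{SW1}
\begin{equation}\label{eq:gauss}
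|G(\theta)|\lesssim q^{-\delta}\qquad\text{if $\theta$ has order $q$.}
\end{equation}
We take $\delta$ so small that this holds also for polynomials in $2k$
variables.

For $i\ge0$ let $\cD_i$ be the partition of $\ZZ^d$ into the \emph{boxes of
level $i$}, namely the sets $\ZZ^d\cap2^{iA}(n+[0,1)^d)$, $n\in\ZZ^d$. Let
$E_i$ be the corresponding conditional expectation, and
$\Delta_i=E_i-E_{i+1}$. Scalar operators such as these also act on
vector-valued functions. To $g:\ZZ^d\to\mathbb C$ we attach the measure-valued
function $\bg(x)=g(x)\delta_x$. If $u(x)$ is a function on $Y$ for each
$x\in\ZZ^d$, we write $u^\natural(x)=u(x)(x)$.

\begin{lemma}\label{lem:sample}
If $\Psi\ge0$ has height at most $2^i$ and $B\in\cD_i$, then
$\sum_{x\in B}\Psi(x)\lesssim|B|\int_Y\Psi$. If all elements of $\Theta$ have
order at most $2^{i/2}$, then
$\|\bP_\Theta E_i\bg(x)\|_{L^2(Y)}^2\lesssim E_i(|g|^2)(x)$.
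\end{lemma}

\begin{proof}
Majorize $\one_B$ by a product of Fej\'er kernels of total mass $O(|B|)$ whose
Fourier transform is supported in $|\xi|_\infty<2^{-i}$. By Poisson summation
only the constant term of $\Psi$ contributes. The second assertion is dual to
the first one for $\Psi=|v|^2$, $v=\bP_\Theta v$.
\end{proof}

\subsection{Weyl's estimates and the model operator}
For $I=[t,t']\subseteq[2^j,2^{j+1}]$ let $D_I=\cR_{t'}-\cR_t$. Put
$I_j(t)=[2^j,\min\{\max\{t,2^j\},2^{j+1}\}]$, so that
$\cR_t=\cR_1+\sum_{j\ge0}D_{I_j(t)}$. Counting lattice points in an annulus
gives
\begin{equation}\label{eq:trivial}
\|V_1(\cR_tg:t\in I)\|_{\ell^s}\lesssim2^{-j}(|I|+1)\|g\|_{\ell^s},
\qquad1\le s\le\infty.
\end{equation}
Let $K_I$ be $|B_{t'}|^{-1}\one_{B_{t'}}-|B_t|^{-1}\one_{B_t}$ for the
averages, and $K\one_{B_{t'}\setminus B_t}$ for the singular integrals. Put
$\sigma_I(\xi)=\int e(-\xi\cdot\cQ(y))K_I(y)\,dy$. Since $\int K_I=0$, van der
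Corput's lemma (see \cite{SW2} and \cite[Sections 4 and 6]{MST}) gives
\begin{equation}\label{eq:vdc}
|\sigma_I(\xi)|\lesssim\min\{2^{-j}|I|,\ |2^{jA}\xi|,\ |2^{jA}\xi|^{-\delta}\}.
\end{equation}
Let $S_I^0$ be the operator on $\ell^2(\ZZ^d)$ with multiplier $\sigma_I(\xi)$,
$\xi\in[-\frac12,\frac12)^d$, and set
\[
S_I=E_{j'}S_I^0E_{j'},\qquad j'=\lceil j/2\rceil.
\]

\begin{lemma}\label{lem:haar}
In the operator norm of $\ell^2$ we have $\|S_I-S_I^0\|\lesssim2^{-\delta j}$
and
\[
\|\Delta_{j+s'}S_I\Delta_{j+s}\|\lesssim(2^{-j}|I|)^{3/4}2^{-\delta(|s|+|s'|)}.
\]
The last operator vanishes unless $j+s\ge j'$ and $j+s'\ge j'$.
\end{lemma}

\begin{proof}
Let $U_i$ be convolution with the normalized indicator of the box of level $i$
that contains $0$. By \eqref{eq:vdc},
$\|S_I^0(1-U_{j-n})\|+\|S_I^0U_{j+n}\|\lesssim2^{-\delta n}$. Also
$\|(1-U_i)E_{i+n}\|+\|U_{i+n}(1-E_i)\|\lesssim2^{-n/2}$, because only a
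boundary layer of relative size $O(2^{-n})$ in a box of level $i+n$
contributes. Taking $n=\lfloor s/2\rfloor$ we get
$\|S_I^0(1-E_{j-s})\|+\|S_I^0E_{j+s}\|\lesssim2^{-\delta s/2}$ for $s\ge0$, and
likewise for the adjoint of $S_I^0$. It remains to take a geometric mean with
$\|S_I^0\|\lesssim2^{-j}|I|$.
\end{proof}

\begin{lemma}\label{lem:circle}
There is $c_0\in(0,1/5]$ with the following property. If $\Theta$ contains all
frequencies of order at most $R$, and none of order greater than $2^{c_0j}$,
then
\[
\|D_Ig-(\cG\bP_\Theta S_I\bg)^\natural\|_{\ell^2}\lesssim R^{-c_0}\|g\|_{\ell^2}.
\]
\end{lemma}

\begin{proof}
We have $(\cG\bP_\Theta S_I\bg)^\natural
=\sum_{\theta\in\Theta}G(\theta)e_\theta S_I(e_{-\theta}g)$ and
$|\Theta|\le2^{(d+1)c_0j}$. For small $c_0$, Lemma \ref{lem:haar} lets us
replace $S_I$ by $S_I^0$. So we must compare the multiplier $m_I(\xi)$ of $D_I$
with $\sum_{\theta\in\Theta}G(\theta)\sigma_I(\xi-\theta)$.

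Let $\eta=1/(10d)$. For $\theta$ of order $q\le2^{d\eta j}$, call
$\{\xi:|2^{jA}(\xi-\theta)|_\infty\le2^{\eta j}\}$ the major arc at $\theta$.
These arcs are disjoint for large $j$. On the arc at $\theta$, summing over
residue classes modulo $q$ gives
$m_I(\xi)=G(\theta)\sigma_I(\xi-\theta)+O(2^{-j/2})$, as in
\cite[Propositions 4.1 and 6.1]{MST}. If $\theta\notin\Theta$, the main term is
$O(R^{-\delta})$ by \eqref{eq:gauss}.

If $\xi$ lies on no major arc, Dirichlet's principle gives $\gamma$ and a
reduced fraction $a/q$ with $|\xi_\gamma-a/q|\le q^{-2}$ and
$2^{\eta j}\le q\le2^{(|\gamma|-\eta)j}$. Under this condition Weyl's
inequality \cite[Proposition 3]{SW1} states that
$|m_I(\xi)|\lesssim2^{-\delta'j}$ for some $\delta'>0$. Finally, each
$\theta\in\Theta$ whose arc does not contain $\xi$ contributes
$O(2^{-\delta\eta j})$ by \eqref{eq:vdc}. Since $R\le2^{c_0j}$, the lemma
follows for small $c_0$.
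\end{proof}

\subsection{A weighted multi-frequency estimate}

\begin{lemma}\label{lem:multi}
Let $q_0,L,H\in\NN$, and let $\rho\ge0$ have height at most $H$. Let
$\mathcal H$ be the span of the characters $e_\theta$ for which $q_0\theta$ has
order at most $L$. Let $j$ run over a finite interval of integers with
$2^{j/2}\ge q_0HL^2$, and let $h_j\in\ell^2(\ZZ^d;\mathcal H)$. For
$s,s'\in\ZZ$ put $u_t=\sum_j\Delta_{j+s'}S_{I_j(t)}\Delta_{j+s}h_j$. Then
\[
\sum_x\rho(x)\cV(u_t^\natural(x):t\ge1)^2\lesssim
\Lambda^2\log^2(2L)\,4^{-\delta(|s|+|s'|)}
\sum_{j:\,j+s\ge j/2}\sum_x\|\Delta_{j+s}h_j(x)\|_{L^2(\rho)}^2.
\]
\end{lemma}

\begin{proof}
If $u:\ZZ^d\to\mathcal H$ is constant on boxes of level $j'$, then Lemma
\ref{lem:sample} gives
\begin{equation}\label{eq:diag}
\sum_x\rho(x)|u^\natural(x)|^2\lesssim\sum_x\|u(x)\|_{L^2(\rho)}^2.
\end{equation}
Use \eqref{eq:longshort} with the times $2^j$. Inside $[2^j,2^{j+1}]$ apply
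\eqref{eq:RM}, \eqref{eq:diag} and Lemma \ref{lem:haar}. The $2^n$ dyadic
subintervals of length $2^{j-n}$ contribute a factor $2^{n/2}2^{-3n/4}$, which
is summable. This handles the short variations.

The long variation is that of the partial sums of the martingale differences
$d_j=\Delta_{j+s'}S_{[2^j,2^{j+1}]}\Delta_{j+s}h_j$. By Lemma \ref{lem:haar} it
suffices to obtain the bound
$\Lambda^2\log^2(2L)\sum_j\sum_x\|d_j(x)\|^2_{L^2(\rho)}$. There are $O(L^2)$
indices with $2^{j/2}<q_0H\cdot L!$, and for these we use \eqref{eq:RM},
\eqref{eq:diag} and orthogonality. The other $d_j$ are constant on boxes whose
sides are at least $q_0H\cdot L!$, and their values are periodic modulo
$q_0L!$. Hence Lemma \ref{lem:sample} applies on each such box to
$y\mapsto\rho(y)\cV(\sum_{j\le n}d_j(x)(y):n\in\NN)^2$. We conclude by Lemma
\ref{lem:lep}, applied in the variable $x$ for each fixed $y\in Y$.
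\end{proof}

\section{Estimates for spread measures}\label{sec:4}

Fix an integer $J\ge4/\delta$, and put
\[
\kappa=10^{-4},\qquad\eps=\min\{\delta,\kappa/10\},\qquad b=Jd+3,\qquad
C_1=2+2Jd/\eps.
\]
Let $\ell\ge\ell_0$, where $\ell_0$ is a large constant chosen last, and put
$P=\ell^{5/4}$ and $\beta_p=1/(2\sqrt p)$. Let $\cK_p$ be the compact convex
set of probability densities $\nu_p\ge1/p$ on $\ZZ_p^d$ that are periodic
modulo $p^J$. Let $\cK=\prod_{p\le P}\cK_p$. For $\nu\in\cK$ we set $\nu_p=1$
for $p>P$, and
\begin{equation}\label{eq:nubeta}
\nu^\beta(y)=\prod_{p\le P}\nu_p(y_p)^{\beta_p}
\le\exp(CP^{1/2})\le e^{\ell/2}.
\end{equation}
We call $\nu\in\cK$ a \emph{reference family} if $\nu_p\le p^{2\eps}$ for all
$p$. Fix one. For $\alpha\ge1$, a positive measure $\mu$ on $Y$ is
\emph{$(\alpha,H)$-spread} if
\begin{itemize}
\item[(S1)] $\mu(z+q^JY)\le\alpha q^{2\eps-Jd}$ whenever $z\in Y$ and $q^J\le H$;
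\item[(S2)] $\int(\nu')^\beta/\nu^\beta\,d\mu\le\alpha$ for every $\nu'\in\cK$;
\item[(S3)] $\int\Psi\,d\mu\le e^{2C_1\ell}\int_Y\Psi$ for every $\Psi\ge0$ of
height at most $H$.
\end{itemize}
The zero measure is spread, and so is any average of spread measures.

For a measure $\mu$ on $\ZZ_p^d$ let $\mu_{[i]}$ be the density of its
reduction modulo $p^{iJ}$, and put
\[
\Pi_{p,0}\mu=\mu(\ZZ_p^d)\nu_p,\qquad\Pi_{p,1}\mu=\mu_{[1]}-\Pi_{p,0}\mu,\qquad
\Pi_{p,i}\mu=\mu_{[i]}-\mu_{[i-1]}\quad(i\ge2).
\]
On $Y$ let $\Pi_q=\bigotimes_p\Pi_{p,v_p(q)}$. Then
$\Pi_q\mu=\mu^{(q)}\prod_{p\nmid q}\nu_p$, where the function $\mu^{(q)}$ is
periodic modulo $q^J$. Factor $q=q_1q_2q_3$, where $q_3$ collects the prime
powers with $v_p(q)\ge2$, while $q_1$ and $q_2$ collect the remaining primes
$p\le P$ and $p>P$, respectively. Define a Hilbert seminorm on measures by
\[
\|\mu\|_R^2=\sum_{q\sim R}q^{-1+2\kappa}q_3^{-1}\|\mu^{(q)}\|_{L^2(Y)}^2,
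\]
and let $\langle\cdot,\cdot\rangle_R$ be its inner product. Since
$\|\delta_z^{(q)}\|_2\le2^{\omega(q)}q^{Jd/2}$, we have
\begin{equation}\label{eq:crude}
\|\mu\|_R\le R^{b/2}|\mu|(Y).
\end{equation}

\subsection{Small primes}
We shall use the following moment bound twice. Take a product probability space
indexed by primes. For squarefree $n$ let $\varphi_n$ be a real function with
$|\varphi_n|\le1$ that depends only on the coordinates $p\mid n$ and has mean
zero in each of them. Then for $c_p>0$ and even $M$
\begin{equation}\label{eq:moment}
\int\Big(\sum_n\varphi_n\prod_{p\mid n}c_p\Big)^M
\le\prod_p\big((1+c_p)^M-Mc_p\big).
\end{equation}
Indeed, a term of the expansion vanishes if some prime occurs in it exactly
once.

\begin{lemma}\label{lem:small}
Let $\mu$ satisfy {\rm(S2)}. For squarefree $n$ composed of primes $p\le P$,
let $\varphi_n$ be real and periodic modulo $n^J$, with $|\varphi_n|\le1$ and
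$\int\varphi_n\nu_p\,dy_p=0$ for $p\mid n$. Then for every even $M$
\[
\int\Big(\sum_nn^{-99/100}\varphi_n\Big)^Md\mu\lesssim_M\alpha.
\]
\end{lemma}

\begin{proof}
Dividing by $\alpha$, we may assume that $\alpha=1$, so that $\mu(Y)\le1$. Let
$\mu(F)>0$, and let $\lambda_p$ be the density modulo $p^J$ of
$\mu(\,\cdot\,|F)$. Apply (S2) with $\nu'_p=(1-1/p)\lambda_p+1/p$. By Jensen's
inequality,
\[
\log\frac1{\mu(F)}\ge\sum_{p\le P}\beta_p\int\lambda_p\log\frac{\nu'_p}{\nu_p}
\ge\sum_{p\le P}\beta_p\int\lambda_p\log\frac{\lambda_p}{\nu_p}-C.
\]
The inequalities of Pinsker and Cauchy--Schwarz now give, for every $L\ge1$,
\begin{equation}\label{eq:pinsker}
\sum_{p\le\min\{L,P\}}\|\lambda_p-\nu_p\|_1
\lesssim L^{3/4}\Big(1+\log\frac1{\mu(F)}\Big).
\end{equation}

For a set $T$ of primes $p\le P$ let $p_T$ be their product. Let $\mu_T$ and
$\nu_T$ be the reductions modulo $p_T^J$ of $\mu$ and of the measure
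$\prod_p\nu_p$. Every point has $\nu_T$-mass at least $p_T^{-b}$. With
$\vartheta=1/(100b)$ put
\[
Z(T)=\sum_z\mu_T(z)^{1+\vartheta}\nu_T(z)^{-\vartheta}\le p_T^{1/100}.
\]
Let $T$ be random, containing each $p\le P$ independently with probability
$\pi_p=\frac12p^{-97/100}$. We claim that
\begin{equation}\label{eq:renyi}
\EE Z(T)\lesssim1.
\end{equation}

For $p\notin T$ let $\lambda_{p,z}$ be the density modulo $p^J$ of $\mu$
conditioned on the class $z$. Then
\[
Z(T\cup\{p\})-Z(T)=\sum_z\mu_T(z)^{1+\vartheta}\nu_T(z)^{-\vartheta}
\Big(\int(\lambda_{p,z}/\nu_p)^{1+\vartheta}\nu_p-1\Big),
\]
and the last bracket lies between $0$ and
$2p^{1/100}\|\lambda_{p,z}-\nu_p\|_1$. Apply \eqref{eq:pinsker}, together with
$\log(1/\mu_T)\le b\log p_T+\log(\nu_T/\mu_T)$ and
$u^\vartheta\log(1/u)\le1/\vartheta$. This gives
\begin{equation}\label{eq:incr}
\sum_{p\le\min\{L,P\},\ p\notin T}\big(Z(T\cup\{p\})-Z(T)\big)
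\lesssim L^{76/100}(1+Z(T))(1+\log p_T).
\end{equation}

We switch on the primes one dyadic block at a time. Fix a dyadic $L$ and
$t\in[0,1]$. Let $\EE_t$ refer to the probabilities $\pi_p$ for $p\le L/2$,
$t\pi_p$ for $L/2<p\le L$, and $0$ for $p>L$. On the event
$\log p_T>L^{1/10}$ we have
$(1+Z(T))(1+\log p_T)\lesssim\exp(-L^{1/10}/100)\,p_T^{3/100}$. Moreover
$\EE_tp_T^{3/100}\le\exp(CL^{6/100})$. Therefore
\[
\EE_t\big[(1+Z(T))(1+\log p_T)\big]\lesssim L^{1/10}(1+\EE_tZ).
\]
Since $\pi_p\le1/2$, it follows from \eqref{eq:incr} that
\[
\frac d{dt}\EE_tZ\le2\sum_{L/2<p\le L}\pi_p\,
\EE_t\big[\one_{p\notin T}(Z(T\cup\{p\})-Z(T))\big]
\lesssim L^{-11/100}(1+\EE_tZ).
\]
Thus each block multiplies $1+\EE Z$ by at most $\exp(CL^{-11/100})$. As
$Z(\emptyset)\le1$, this proves \eqref{eq:renyi}.

Finally, $\sum_nn^{-99/100}\varphi_n=\EE U_T$, where
$U_T=\sum_{n\mid p_T}2^{\omega(n)}n^{-1/50}\varphi_n$. Let $M'=M(1+1/\vartheta)$.
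By the inequalities of Jensen and H\"older,
\[
\int(\EE U_T)^Md\mu\le\EE\int U_T^M\,d\mu_T\le(\EE Z(T))^{1/(1+\vartheta)}
\Big(\EE\int U_T^{M'}d\nu_T\Big)^{\vartheta/(1+\vartheta)}.
\]
By \eqref{eq:moment} the last expectation is at most
$\prod_p(1+C_M\pi_pp^{-1/25})\lesssim_M1$.
\end{proof}

\subsection{A tail estimate}

\begin{lemma}\label{lem:tail}
There are constants $C$ and $C_2$ such that, if $\mu$ is
$(\alpha,(e^\ell R)^{C_2})$-spread and $U(z)=\langle\delta_z,\mu\rangle_R$, then
\[
\mu\{|U|>C\alpha R^{-\kappa}\}\lesssim\alpha R^{-5b}.
\]
\end{lemma}

\begin{proof}
By \eqref{eq:crude} we may assume that $R$ is large. We have
$\|\delta_z^{(q)}\|_1\le2^{\omega(q)}$. By (S1) and $\nu_p\le p^{2\eps}$, also
$\|\mu^{(q)}\|_\infty\le2^{\omega(q)}q^{2\eps}\alpha$. Hence
\[
U=C\alpha R^{3\kappa}U',\qquad U'=\sum_{q\sim R}q^{-1}q_3^{-1}\varphi_q,
\]
where $\varphi_q$ is real and periodic modulo $q^J$, $|\varphi_q|\le1$, and
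$\int\varphi_q\nu_p\,dy_p=0$ for $p\mid q_1q_2$. Since $4\kappa<1/800$, it
suffices to estimate $\mu\{|U'|>3R^{-1/800}\}$.

One of $q_1,q_2,q_3$ is at least $R^{1/4}$, and the terms with
$q_3\ge R^{1/4}$ add up to $O(R^{-1/4})$. Assign each remaining $q$ to an index
$i\in\{1,2\}$ with $q_i\ge R^{1/4}$, and write $q=mq_i$. Then
\[
U'=O(R^{-1/4})+R^{-1/400}(W^1+W^2),\qquad W^i=\sum_{m\le R}m^{-1}W^i_m,\qquad
W^i_m=\sum_{n}n^{-99/100}\varphi^i_{m,n}.
\]
Here $n=q_i$ is coprime to $m$, and $\varphi^i_{m,n}$ is $\varphi_{mn}$ times a
number in $[0,1]$. We need $\mu\{|W^i|>R^{1/800}\}\lesssim\alpha R^{-5b}$ for
$i=1,2$.

If the residue modulo $m^J$ is frozen, $W_m^1$ becomes a function to which
Lemma \ref{lem:small} applies. Summing over the at most $R^{Jd}$ residues gives
$\int(W^1_m)^Md\mu\lesssim_M\alpha R^{Jd}$. Hence
$\int(W^1)^Md\mu\lesssim_M\alpha R^{Jd}\log^MR$, and Chebyshev's inequality
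with a large fixed $M$ settles the case $i=1$.

For $i=2$ let $M$ be the least even integer above
$1600(5b+2C_1\ell/\log R)$. Then $M\lesssim\ell$, so $Mp^{-99/100}\le1$ for
$p>P$, and
\[
\sum_{p>P}M^2p^{-198/100}\lesssim M^2P^{-98/100}=o(M)
\qquad\text{as }\ell\to\infty.
\]
Apply \eqref{eq:moment} for Haar measure, with the residue modulo $m^J$ frozen.
It gives $\|W_m^2\|_{L^M(Y)}\le e$. The function $(W^2)^M$ has height at most
$R^{JM}\le(e^\ell R)^{C_2}$, so (S3) yields
\[
\mu\{|W^2|>R^{1/800}\}\le e^{2C_1\ell}\big(e\log(eR)R^{-1/800}\big)^M
\le e^{2C_1\ell}R^{-M/1600}\le R^{-5b}.\qedhere
\]
\end{proof}

\subsection{A square function estimate}

\begin{lemma}\label{lem:energy}
Let $h_i$, $i_1\le i\le i_2$, be finitely supported functions on $\ZZ^d$ whose
values are positive measures on $Y$. Assume that $h_i\le h_{i+1}$ and that
every $E_ih_i(x)$ is $(\alpha,(e^\ell R)^{C_2})$-spread. Then, with
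$\fm=\sum_xh_{i_2}(x)(Y)$,
\[
\sum_i\sum_x\|\Delta_ih_i(x)\|_R^2\lesssim\alpha R^{-\kappa}\fm.
\]
\end{lemma}

\begin{proof}
Set $h_i=h_{i_2}$ for $i>i_2$ and $h_{i_1-1}=0$. For $i\ge i_1$ put
$F_i=E_ih_i$ and $L_i=E_i(h_i-h_{i-1})\ge0$. All values of $F_i$ are spread,
$F_i\to0$ as $i\to\infty$, and $\sum_i\sum_xL_i(x)(Y)=\fm$. Since
$\Delta_ih_i=F_i-E_{i+1}F_i$ and $E_iF_{i-1}=F_i-L_i$, orthogonality gives
\begin{equation}\label{eq:doob}
\Sigma:=\sum_{i\ge i_1}\sum_x\|\Delta_ih_i\|_R^2
=\sum_{i\ge i_1}\sum_x\big(\|F_i\|_R^2-\|F_i-L_i\|_R^2\big)
\le2\sum_{i\ge i_1}\sum_x\langle L_i,F_i\rangle_R.
\end{equation}
In particular $\Sigma\le2\alpha R^b\fm$, by \eqref{eq:crude}.

For $B\in\cD_i$ let $F_B$ be the value of $F_i$ on $B$. Put
$\eta=\alpha R^{-b}$. Select the maximal boxes of level at least $i_1$ with
$\|F_B\|_R>\eta$. Inside each selected $B$ select the maximal boxes $B'$ with
$\|F_{B'}-F_B\|_R>\eta$, and continue in this way. We have
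\[
F_i=\sum_{n\ge i}\Delta_nh_n-\sum_{n>i}L_n.
\]
On each selected box, one of these two sums has moved by more than $\eta/2$
since the previous selection. The first sum is a martingale. By optional
stopping and \eqref{eq:crude},
\begin{equation}\label{eq:stop}
\sum_{B\text{ selected}}|B|\le4\eta^{-2}\Sigma+2\eta^{-1}R^{b/2}\fm
\lesssim\alpha^{-1}R^{3b}\fm.
\end{equation}

Given $(i,x)$, let $B$ be the smallest selected box of level at least $i$ that
contains $x$, and put $F_B=0$ if there is none. Then
$\|F_i(x)-F_B\|_R\le\eta$. Let $X_B\subseteq Y$ be the exceptional set of Lemma
\ref{lem:tail} for the measure $F_B$. Since
$|\langle\delta_z,F_B\rangle_R|\le\alpha R^b$ for all $z$, we get
\[
\langle L_i(x),F_i(x)\rangle_R\lesssim
(\eta R^{b/2}+\alpha R^{-\kappa})L_i(x)(Y)+\alpha R^bL_i(x)(X_B).
\]
The sum of $L_i(x)$ over $x\in B$ and over $i$ up to the level of $B$ is
$|B|F_B$. So by Lemma \ref{lem:tail} and \eqref{eq:stop}, the last terms add up
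to $O(\alpha R^b\cdot\alpha R^{-5b}\cdot\alpha^{-1}R^{3b}\fm)$. Inserting this
in \eqref{eq:doob} completes the proof.
\end{proof}

\section{Variation estimates for spread sequences}\label{sec:5}

Fix a reference family $\nu$, a point $a\in\ZZ^d$, and a modulus
$q_0=m^J\le e^{C_1\ell}$. Let $\iota(z)=a+q_0z$. For $g$ supported in
$a+q_0\ZZ^d$ put $\tilde\bg(x)=g(x)\delta_{\iota^{-1}(x)}$, so that
$\bg=\iota_*\tilde\bg$.

Let $j_0$ be the least even integer above $C_3\ell$, and for $j\ge j_0$ put
\[
R_j=2^{\lfloor cj_0\rfloor}\quad\text{if }j\le\ell^2,\qquad
R_j=2^{\lfloor cj\rfloor}\quad\text{if }j>\ell^2.
\]
Every height that occurs below at scale $j$ is at most $(e^\ell R_j)^C$, with
$C$ independent of $c$ and $C_3$. We choose $c$ small, then $C_3$ large, then
$\ell_0$ large. In this way all these heights are at most $2^{c_0j}$, and $R_j$
exceeds any prescribed power of $e^\ell$.

For $j_1\ge j_0$ and finitely supported functions $g_j$, $j_0\le j\le j_1$, on
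$a+q_0\ZZ^d$, write
\[
\cR_t[g]=\sum_{j_0\le j\le j_1}D_{I_j(t)}g_j.
\]

\begin{proposition}\label{prop:node}
Suppose that $0\le g_j\le g_{j+1}\le g\le e^{C_1\ell}$, and that
$E_i\tilde\bg_j(x)$ is $(2^{1+\eps|i-j|},2^{j/4})$-spread for all $x$, $j$ and
$i\ge j/2$. Then
\[
\sum_x\varrho(x)^{-1}\cV(\cR_t[g](x):t\ge1)^2\lesssim\Lambda^2\|g\|_{\ell^1}
\]
for a weight $\varrho\ge1$ whose averages over boxes of level $j_1$ are $O(1)$.
If $q_0=1$ and $\nu\equiv1$, then $\varrho$ is constant.
\end{proposition}

The proof occupies the next four subsections.

\subsection{Local estimates}
The operator $\cG'=\cG\iota_*$ is a tensor product of positive operators
$\cG'_p$ on $\ZZ_p^d$. Let $u_p=\cG'_p1$ and $u=\prod_pu_p$. Then $u_p=1$ for
$p\nmid q_0$, and $u\le q_0^d$. We use the convention $0/0=0$.

\begin{lemma}\label{lem:local}
We have $\int|\cG_p'\varphi|^2/u_p=\sum_\theta\Gamma_p(\theta)|\hat\varphi(\theta)|^2$,
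where $0\le\Gamma_p\le1$, and $\Gamma_p(\theta)\lesssim\min\{p^{-1},p^{-\delta n}\}$
if $\theta$ has order $p^n>1$.
\end{lemma}

\begin{proof}
Let $v=v_p(q_0)$ and $\cQ_x(h)=(\cQ(x+q_0h)-\cQ(x))/q_0$. Since $\cQ$ contains
the linear monomials, the cosets $a+\cQ(x)+q_0\ZZ_p^d$ are disjoint for
distinct $x$ modulo $p^v$. Plancherel's theorem on each coset gives the
identity, with
\[
\Gamma_p(\theta)=\int\Big|\int e(\theta\cdot\cQ_x(h))\,dh\Big|^2dx
=\iint e(\theta\cdot\cQ_x(h))\,dh\,dx,\qquad x,h\in\ZZ_p^k.
\]
The coefficient of $h_i\,x^\gamma/x_i$ in the phase is $\gamma_i\theta_\gamma$.
So \eqref{eq:gauss} in $2k$ variables gives
$\Gamma_p(\theta)\lesssim p^{-\delta n}$.

For the other bound we may assume that $p>N_0$. Then $F=p^n\theta\cdot\cQ$ is a
nonconstant polynomial modulo $p$, of degree less than $p$. Suppose that $v=0$
and $n=1$. Choose a variable on which $F$ depends. Its leading coefficient in
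that variable vanishes on a proportion $O(1/p)$ of the other variables, and
elsewhere Weil's bound applies. Hence $\Gamma_p(\theta)\lesssim1/p$. Suppose now
that $v+n\ge2$. Replace $h$ by $h+p^{n-1}h'$ in the inner integral and average
over $h'$. Only those $h$ with $\nabla F(x+q_0h)\equiv0\pmod p$ survive. The
pairs $(x,h)$ with this property have measure at most $N_0/p$.
\end{proof}

For $i\ge1$, functions in the range of $\Pi_{p,i}$ involve only frequencies of
order greater than $p^{(i-1)J}$. Since $\delta J\ge4$, the squared norm of
$\cG'_p:L^2\to L^2(1/u_p)$ on this range is
\begin{equation}\label{eq:local}
O(p^{-1})\quad\text{if }i=1,\qquad O(p^{-2i})\quad\text{if }i\ge2.
\end{equation}

\subsection{The weights}
Put $\tilde\nu_p=(1-p^{-\kappa})\nu_p+p^{-\kappa}$, $w_p=\cG'_p\tilde\nu_p$ and
$w=\prod_pw_p$. Then $p^{-\kappa}u_p\le w_p\le p^{2\eps}u_p$. If $p\nmid q_0$,
Lemma \ref{lem:local} gives $\|w_p-1\|_2^2\lesssim p^{-1+2\eps}$, and so
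\begin{equation}\label{eq:w4}
\|\sqrt{w_p}-1\|_4\le\|w_p-1\|_4\lesssim p^{-1/4+2\eps}.
\end{equation}
We claim that there are functions $\rho_j\ge0$ of height at most $R_j^C$,
depending only on whether $j\le\ell^2$, such that
\begin{equation}\label{eq:rho}
\|\rho_j-w\|_{L^2(Y)}\le R_j^{-4b}.
\end{equation}
For $j>\ell^2$ take $\rho_j=w$, whose height is at most $q_0e^{CP}\le R_j$. For
$j\le\ell^2$ take
\[
\rho_j=\Big(\prod_{p\mid q_0}w_p\Big)
\Big(\sum_{n\le N}\prod_{p\mid n}(\sqrt{w_p}-1)\Big)^2,
\]
where $n$ runs over squarefree products of primes $p\le P$ not dividing $q_0$.
Its height is at most $q_0^2N^{2J}$, and it equals $w$ if $N=\infty$. By
\eqref{eq:w4}, the terms with $n>N$ have total $L^4$ norm at most
\[
N^{-1/100}\prod_{p\le P}(1+Cp^{-23/100})\le N^{-1/100}e^\ell,
\]
and the full sum has $L^4$ norm at most $e^\ell$. Since
$\prod_{p\mid q_0}w_p\le q_0^{d+1}$, we get \eqref{eq:rho} when $N$ is a large
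fixed power of $R_j$. We set $\varrho=1+\rho_{j_0}+\rho_{j_1}$. By Lemma
\ref{lem:sample} it has the properties stated in Proposition \ref{prop:node}.

Define $\tilde\Pi_q$ and $\tilde\mu^{(q)}$ like $\Pi_q$ and $\mu^{(q)}$, with
$\tilde\nu$ in place of $\nu$. Then
\[
\cG'\tilde\Pi_q\mu=w\cdot\Omega_q\mu,\qquad
\Omega_q\mu=\Big(\bigotimes_{p\mid q}\cG'_p\Big)\tilde\mu^{(q)}\Big/\prod_{p\mid q}w_p.
\]
The function $\Omega_q\mu$ is periodic modulo $q_0q^J$, and
\begin{equation}\label{eq:sup}
\|\Omega_q\mu\|_\infty\le q^\kappa\|\tilde\mu^{(q)}\|_\infty
\le q^{Jd}\|\tilde\mu^{(q)}\|_2.
\end{equation}
These functions are pairwise orthogonal in $L^2(w)$. To see this, let
$i=v_p(q)>v_p(q')$ and integrate in $y_p$. If $i=1$, then $\Omega_{q'}\mu$ does
not depend on $y_p$, and $w\,\Omega_q\mu$ has integral zero. If $i\ge2$, then
$\Omega_{q'}\mu$ is constant on the cosets of $q_0p^{(i-1)J}\ZZ_p^d$, and
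$w\,\Omega_q\mu$ has integral zero on each of them. By \eqref{eq:local} and
$w_p\ge p^{-\kappa}u_p$,
\[
\|\Omega_q\mu\|^2_{L^2(w)}\le C^{\omega(q)}q^{-1+\kappa}q_3^{-1}\|\tilde\mu^{(q)}\|_2^2.
\]

Put $\cT_R=\sum_{q\sim R}\Omega_q$. For $R\le R_j$, the bounds \eqref{eq:rho}
and \eqref{eq:sup} let us pass from $w$ to $\rho_j$, and we obtain
\[
\|\cT_R\mu\|^2_{L^2(\rho_j)}\lesssim
R^{-\kappa/4}\sum_{q\sim R}q^{-1+3\kappa/2}q_3^{-1}\|\tilde\mu^{(q)}\|_2^2.
\]
Next, $\tilde\mu^{(q)}=\sum_{n\mid q_1}\mu^{(q/n)}\prod_{p\mid n}(\nu_p-\tilde\nu_p)$
and $\|\nu_p-\tilde\nu_p\|_2^2\le p^{-2\kappa+2\eps}$. We apply the
Cauchy--Schwarz inequality, at the cost of $2^{\omega(q)}\lesssim q^{\kappa/4}$.
The resulting series $\sum_nn^{-1-\kappa/4+2\eps}$ converges, so
\begin{equation}\label{eq:piece}
\|\cT_R\mu\|^2_{L^2(\rho_j)}\lesssim R^{-\kappa/4}\sum_{R'\le R}\|\mu\|_{R'}^2,
\qquad R\le R_j.
\end{equation}

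\subsection{Approximation}

\begin{lemma}\label{lem:approx}
If $j\ge j_0$, $I\subseteq[2^j,2^{j+1}]$, and $g$ is finitely supported in
$a+q_0\ZZ^d$, then
\[
\Big\|D_Ig-\rho_j\sum_{R\le R_j}(\cT_RS_I\tilde\bg)^\natural\Big\|_{\ell^2}
\lesssim R_j^{-c_0}\|g\|_{\ell^2}.
\]
\end{lemma}

\begin{proof}
Write $R=R_j$. Let $\Pi^0_{p,i}$ and $\Pi_q^0$ be the operators associated with
$\nu\equiv1$. They are Fourier projections. Put $\bP=\sum_{q\le R}\Pi_q^0$, and
let $\Theta$ be the set of those $\theta$ with $q_0q^J\theta=0$ for some
$q\le R$. Then $\cG\bP_\Theta\iota_*=\cG'\bP$, and Lemma \ref{lem:circle}
applies to $\Theta$. It suffices to show that
\begin{equation}\label{eq:compare}
\Big\|\cG'\bP-\rho_j\sum_{q\le R}\Omega_q\Big\|_{L^2(Y)\to L^2(Y)}\lesssim R^{-1/5}.
\end{equation}
Indeed, this operator factors through $\bP$, and its values have height at most
$R^C$. So the two parts of Lemma \ref{lem:sample}, with $i=j'$, transfer
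\eqref{eq:compare} to $\ell^2(\ZZ^d)$.

By \eqref{eq:rho}, \eqref{eq:sup} and $\|\tilde\mu^{(q)}\|_2\le q^2\|\mu\|_2$,
we may replace $\rho_j$ by $w$ in \eqref{eq:compare}. It remains to estimate
$\cG'(\sum_{q\le R}\tilde\Pi_q-\bP)$. Put
$N_p\mu=\mu(\ZZ_p^d)(\tilde\nu_p-1)$. Then $\tilde\Pi_{p,0}=\Pi^0_{p,0}+N_p$
and $\tilde\Pi_{p,1}=\Pi^0_{p,1}-N_p$. Expanding the tensor products gives
\[
\sum_{q\le R}\tilde\Pi_q-\bP=\sum_{n>1}\Big(\bigotimes_{p\mid n}N_p\Big)\otimes
\sum_{(q,n)=1}c(n,q)\Pi^0_q,\qquad
c(n,q)=\sum_{n'\mid n}(-1)^{\omega(n')}\one_{qn'\le R}.
\]
Here $n$ runs over squarefree products of primes $p\le P$, and $\Pi_q^0$ acts
on the coordinates $p\nmid n$. We have $|c(n,q)|\le2^{\omega(n)}$, and
$c(n,q)=0$ if $qn\le R$.

We compose with $\cG'$ and measure norms from $L^2$ to $L^2(1/u)$. By Lemma
\ref{lem:local}, each $N_p$ contributes $O(p^{-1/2+\eps})$. The inner sum is a
Fourier multiplier, and by \eqref{eq:local} it contributes
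$O(2^{\omega(n)}(R/n)^{-1/4})$. The total is
\[
\lesssim R^{-1/4}\prod_{p\le P}(1+Cp^{-1/4+\eps})\le R^{-1/4}e^\ell.
\]
Passing to $L^2(Y)$ costs a factor $q_0^{d/2}$, and \eqref{eq:compare} follows.
\end{proof}

\subsection{Proof of Proposition \ref{prop:node}}
For the moment let the $g_j$ be arbitrary. Divide each $[2^j,2^{j+1}]$ into
$\lceil R_j^{c_0/2}\rceil$ equal intervals, and apply \eqref{eq:longshort} to
this grid. By \eqref{eq:trivial}, the square function in \eqref{eq:longshort}
has $\ell^2$ norm $O(\sum_jR_j^{-c_0/4}\|g_j\|_{\ell^2})$. On the grid we
replace $\cR_t[g]$ by
\[
\sum_j\rho_j\sum_{R\le R_j}(\cT_RS_{I_j(t)}\tilde\bg_j)^\natural.
\]
By Lemma \ref{lem:approx}, applied to each interval of the grid, the
$1$-variation of the difference obeys the same bound. Note that
$\sum_jR_j^{-c_0/4}\lesssim e^{-C_1\ell}$.

Treat the ranges $j\le\ell^2$ and $j>\ell^2$ separately, so that $\rho_j$ does
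not depend on $j$. Expand $S_I=\sum_{s,s'}\Delta_{j+s'}S_I\Delta_{j+s}$. For
each $R,s,s'$ apply Lemma \ref{lem:multi} with $L=R^J$ and
$h_j=\cT_R\tilde\bg_j$, and then apply \eqref{eq:piece}. Since
$\rho_j^2/\varrho\le\rho_j$, we obtain
\begin{multline}\label{eq:master}
\Big(\sum_x\frac{\cV(\cR_t[g](x))^2}{\varrho(x)}\Big)^{1/2}
\lesssim e^{-C_1\ell}\max_j\|g_j\|_{\ell^2}\\
+\Lambda\sum_R\sum_{s\in\ZZ}R^{-\kappa/10}2^{-\delta|s|}
\Big(\sum_{R'\le R}\mathcal E(R',s)\Big)^{1/2},
\end{multline}
where
\[
\mathcal E(R,s)=\sum_{j:\ R_j\ge R,\ j+s\ge j/2}\ \sum_x\|\Delta_{j+s}\tilde\bg_j(x)\|_R^2.
\]
Under the hypotheses of the proposition, Lemma \ref{lem:energy} with
$h_i=\tilde\bg_{i-s}$ gives
$\mathcal E(R,s)\lesssim2^{\eps|s|}R^{-\kappa}\|g\|_{\ell^1}$. Moreover
$\|g_j\|_{\ell^2}^2\le e^{C_1\ell}\|g\|_{\ell^1}$. Since $\eps\le\delta$, the
proposition follows. \qed

\subsection{The $\ell^2$ estimate}\label{sec:l2}
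Take $\ell=\ell_0$, $q_0=1$, $a=0$, $\nu\equiv1$, and $g_j=f$ for all $j$. Then
$\rho_j=1$ and $\|\mu\|_R^2\lesssim R^{-1/2}\sum_{q\sim R}\|\Pi_q^0\mu\|_2^2$.
Orthogonality of the $\Delta_i$ and Lemma \ref{lem:sample} give
\begin{equation}\label{eq:E2}
\mathcal E(R,s)\lesssim R^{-1/2}\|f\|_{\ell^2}^2.
\end{equation}
We use \eqref{eq:master} for $j\ge j_0$ and \eqref{eq:trivial} for $j<j_0$, and
conclude that
\begin{equation}\label{eq:l2}
\|\cV(\cR_tf)\|_{\ell^2}\lesssim\Lambda\|f\|_{\ell^2}.
\end{equation}

\section{The stopping time}\label{sec:6}

\begin{proposition}\label{prop:key}
If $\ell\ge\ell_0$ and $0\le f\le e^\ell$, then $\cV(\cR_tf)\le F_1+F_2$ with
\[
\|F_1\|_{\ell^1}\lesssim\Lambda\ell\|f\|_{\ell^1},\qquad
\|F_2\|_{\ell^2}^2\lesssim\Lambda^2\|f\|_{\ell^1}.
\]
\end{proposition}

By \eqref{eq:trivial}, the scales $j<j_0$ contribute $O(\ell\|f\|_{\ell^1})$ in
$\ell^1$. So we consider only $j_0\le j\le j_\infty$.

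\subsection{Construction of the tree}
A \emph{test of level} $i\ge j_0/2$ is a function
\[
\psi(x)=|B|^{-1}m^{Jd-\eps}\,\one_{B\cap(a+m^J\ZZ^d)}(x)\,
\nu^\beta\big((x-a)/m^J\big),
\]
where $B\in\cD_i$, $m^J\le2^i$, $a\in\ZZ^d$ and $\nu\in\cK$. By
\eqref{eq:nubeta},
\begin{equation}\label{eq:score}
\langle f,\psi\rangle:=\sum_xf(x)\psi(x)\le e^{2\ell}m^{-\eps}.
\end{equation}

A \emph{node} $\fn$ consists of a test $\psi$, a function $0\le\varphi\le f$
supported in $\supp\psi$, and a number $\lambda>0$. Its \emph{level} $j_\fn$ is
that of $\psi$, its \emph{score} is $\sigma_\fn=\langle\varphi,\psi\rangle$,
and its \emph{piece} is $f^\fn=\lambda\varphi\psi$. The root is special. It has
$\psi\equiv1$, $\varphi=f$, $\lambda=1$ and level $j_\infty$. By convention it
has $\sigma_\fn=1$, $|B|=1$, $m=1$, $a=0$ and $\nu\equiv1$.

A node with $j_\fn\ge j_0$ produces children as follows. Start from
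$\varphi'=\varphi$. For $j=j_\fn,j_\fn-1,\dots,j_0$ in turn, repeat the
following step for as long as possible.

\smallskip
\emph{Step.} Maximize $2^{-\eps(j-i)}\langle\varphi',\psi'\rangle$ over all
tests $\psi'$ of levels $i\le j$. The maximum is attained, by compactness. If
it exceeds $2\sigma_\fn$, take a maximizer $\psi'$, and let $\lambda'$ be the
minimum of $\lambda\psi/\psi'$ on $\supp\varphi'\cap\supp\psi'$. Create the
child $(\psi',\varphi'\one_{\supp\psi'},\lambda')$, with \emph{birth time} $j$.
Then replace $\varphi'$ by $\varphi'(1-\lambda'\psi'/(\lambda\psi))$.
\smallskip

Each step subtracts the piece of the child from $\lambda\varphi'\psi$ and
removes a point from $\supp\varphi'$. So the process stops. Let $\varphi_j$ be
the function $\varphi'$ at the end of stage $j$, and put
$f_j^\fn=\lambda\varphi_j\psi$. Then $0\le\varphi_j\le\varphi_{j+1}\le\varphi$,
and
\begin{equation}\label{eq:stopped}
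\langle\varphi_j,\psi'\rangle\le2^{1+\eps(j-i)}\sigma_\fn
\qquad\text{for all tests $\psi'$ of levels $i\le j$.}
\end{equation}

Write $t_\fn$ for the birth time of $\fn$. The score of a child $\fn$ exceeds
that of its parent by a factor of at least $2^{1+\eps(t_\fn-j_\fn)}$. By
\eqref{eq:score}, all scores lie in $[1,e^{2\ell}]$, the tree is finite, and
every node has $m\le e^{2\ell/\eps}$. The pieces of the children of a node add
up to at most its own piece. Induction from the leaves therefore gives
\begin{equation}\label{eq:depth}
\sum_{\fn\ne\text{root}}(1+t_\fn-j_\fn)\|f^\fn\|_{\ell^1}\lesssim\ell\|f\|_{\ell^1}.
\end{equation}
For every $j\in[j_0,j_\infty]$ the construction also gives
\begin{equation}\label{eq:decomp}
f=\sum_{\fn:\ j_\fn\ge j}f_j^\fn+\sum_{\fn\ne\text{root}:\ j_\fn<j\le t_\fn}f^\fn.
\end{equation}

\subsection{The pieces are spread}
Fix a node with $j_\fn\ge j_0$ and parameters $B,m,a,\nu$. Put $q_0=m^J$ and
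\[
g=|B|\varphi\psi/\sigma_\fn,\qquad g_j=|B|\varphi_j\psi/\sigma_\fn.
\]
Then $q_0\le e^{C_1\ell}$ and $g_j\le g\le e^{C_1\ell}$. Let $j/2\le i\le j$,
and let $\mu$ be the value of $E_i\tilde\bg_j$ on a box $B'\in\cD_i$. Put
$\alpha=2^{1+\eps(j-i)}$.

Inequality \eqref{eq:stopped} for the test with parameters $B',m,a,\nu'$ is
exactly (S2). Next let $q^J\le2^{j/4}$ and $z\in\ZZ^d$. Use the test with
parameters $B'$, $mq$, $a+q_0z$ and $\nu'$, where $\nu'_p=1$ for $p\mid q$ and
$\nu'_p(y)=\nu_p(z+q^Jy)$ for $p\nmid q$. It gives
\begin{equation}\label{eq:pin}
\mu(z+q^JY)\le\alpha q^{\eps-Jd}\prod_{p\mid q}\nu_p(z)^{\beta_p}.
\end{equation}

We now check that $\nu$ is a reference family. This is clear for the root. For
any other node, $\psi$ maximizes $\langle\varphi,\cdot\rangle$ among the tests
with box $B$. Hence the probability measure $\mu_0=|B|^{-1}\sum_x\tilde\bg(x)$
satisfies (S2) and \eqref{eq:pin} with $\alpha=1$, and (S2) is an equality for
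$\nu'=\nu$. Let $p\le P$, and let $\lambda_p$ be the density of $\mu_0$ modulo
$p^J$. If $\nu_p(z)>1/p$, we can move a little mass of $\nu_p$ from $z$ to any
other class without leaving $\cK_p$. So $\lambda_p/\nu_p$ is maximal at $z$,
and in particular it is at least $1$ there. By \eqref{eq:pin},
\[
\nu_p(z)\le\lambda_p(z)\le p^\eps\nu_p(z)^{\beta_p}.
\]
Since $\beta_p\le1/2$, this gives $\nu_p\le p^{2\eps}$.

Now \eqref{eq:pin} implies (S1). For (S3), let $\Psi\ge0$ have height at most
$2^{j/4}$. Extended by zero, $\Psi\circ\iota^{-1}$ has height at most
$q_02^{j/4}\le2^i$. So (S3) follows from Lemma \ref{lem:sample} and
$g\le e^{C_1\ell}$. The levels $i>j$ are obtained by averaging. Thus
Proposition \ref{prop:node} applies, with $j_1=j_\fn$.

\subsection{Proof of Proposition \ref{prop:key}}
Insert \eqref{eq:decomp} in $\sum_jD_{I_j(t)}f$. By \eqref{eq:trivial} and
\eqref{eq:depth}, the second sum in \eqref{eq:decomp} contributes
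$O(\ell\|f\|_{\ell^1})$ in $\ell^1$. The root has $g=f$ and a constant weight,
so it gives the term $F_2$.

For any other node, $\|g\|_{\ell^1}=|B|$, and $\cR_t[g]$ is supported in $O(1)$
boxes of level $j_\fn$. By the Cauchy--Schwarz inequality and Proposition
\ref{prop:node},
\[
\|\cV(\cR_t[g])\|_{\ell^1}\lesssim|B|^{1/2}\Lambda\|g\|_{\ell^1}^{1/2}
=\Lambda\|g\|_{\ell^1}.
\]
By homogeneity this node contributes $O(\Lambda\|f^\fn\|_{\ell^1})$. We sum
over the nodes using \eqref{eq:depth}. \qed

\section{Proofs of Theorems \ref{thm:A} and \ref{thm:B}}\label{sec:7}

\subsection{Proof of Theorem \ref{thm:A}}
We may assume that $f\ge0$. Put $\ell_n=2^n\ell_0$,
$f_0=f\one_{f\le e^{\ell_0}}$, and
$f_n=f\one_{e^{\ell_{n-1}}<f\le e^{\ell_n}}$ for $n\ge1$. Apply \eqref{eq:l2}
to $f_0$ and Proposition \ref{prop:key} to each $f_n$. Then
$\Lambda^{-1}\cV(\cR_tf)\le F_1+F_2$, where
\[
\|F_1\|_{\ell^1}\lesssim\sum_{n\ge1}\ell_n\|f_n\|_{\ell^1},\qquad
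\|F_2\|_{\ell^2}^2\lesssim\|f_0\|_{\ell^2}^2
+\Big(\sum_{n\ge1}\|f_n\|_{\ell^1}^{1/2}\Big)^2.
\]
Since $\sum_n\ell_n^{-1}<\infty$, both quantities are
$O(\sum_xf\log(1+f))$. As $\Phi(F_1+F_2)\lesssim F_1+F_2^2$, this proves
\eqref{eq:A}. \qed

\subsection{Proof of Theorem \ref{thm:B} for $p\le2$}
Let $1<p\le3/2$. Apply \eqref{eq:A} to $f/\lambda$, and integrate against
$\lambda^{p-1}d\lambda$. For $u\ge0$ we have
\[
\int_0^\infty\Phi(u/\lambda)\lambda^{p-1}d\lambda\ge\frac{u^p}{p-1},\qquad
\int_0^\infty\frac u\lambda\log\Big(1+\frac u\lambda\Big)\lambda^{p-1}d\lambda
\lesssim\frac{u^p}{(p-1)^2}.
\]
This gives \eqref{eq:B} with $C_p\lesssim(p-1)^{-1/p}\le(p-1)^{-1}$.
Interpolation with \eqref{eq:l2} covers $3/2\le p\le2$. \qed

\subsection{Proof of Theorem \ref{thm:B} for $p>2$}
Here we use \eqref{eq:MST} and the short variation estimate of
\cite[Sections 5 and 7]{MST}, namely
\[
\Big\|\Big(\sum_jV_2(\cR_Nf:N\in[2^j,2^{j+1})\cap\NN)^2\Big)^{1/2}\Big\|_{\ell^p}
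\lesssim_p\|f\|_{\ell^p}.
\]
For $p\ge2$, inequality \eqref{eq:trivial} on unit intervals extends this to
real $N\in[2^j,2^{j+1}]$. In particular, with $D_j=D_{[2^j,2^{j+1}]}$,
\begin{equation}\label{eq:square}
\Big\|\Big(\sum_j|D_jf|^2\Big)^{1/2}\Big\|_{\ell^p}\lesssim_p\|f\|_{\ell^p}.
\end{equation}
It remains to bound the variation in $N$ of $\sum_{j\le N}D_jf$.

For large $n$ let $W=((2^n)!)^J$. Let $E_i^W$ be the conditional expectation
onto the sets $B\cap(a+W\ZZ^d)$, where $B\in\cD_i$ and $a\in\ZZ^d$. Put
$\Delta^W_i=E_i^W-E_{i+1}^W$ and $Q_j=\sum_{|s|\le n}\Delta^W_{j+s}$. Write
\[
\sum_{j\le N}D_jf=(\mathcal A_nf)_N+(\mathcal B_nf)_N,\qquad
(\mathcal B_nf)_N=\sum_{8^n\le j\le N}(1-Q_j)D_jf.
\]
We claim that, for some $c'>0$ and every $p\ge2$,
\begin{equation}\label{eq:AB}
\|\cV(\mathcal A_nf)\|_{\ell^p}\lesssim_pn\Lambda\|f\|_{\ell^p},\qquad
\|\cV(\mathcal B_nf)\|_{\ell^2}\lesssim2^{-c'n}\Lambda\|f\|_{\ell^2}.
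\end{equation}
Granting this, $\mathcal A_{n+1}-\mathcal A_n=\mathcal B_n-\mathcal B_{n+1}$
obeys both bounds. Interpolating between $\ell^2$ and $\ell^{2p}$ and summing
over $n$ proves the theorem, since $\mathcal B_n=0$ once $8^n>j_\infty$.

On the scales $j<8^n$ we have $\cV\le V_2\lesssim V_{2+1/n}$, and
\eqref{eq:MST} applies. For each fixed $s$, Lemma \ref{lem:lep}, Burkholder's
square function inequality and Stein's inequality for conditional expectations
give
\begin{equation}\label{eq:stein}
\Big\|\cV\Big(\sum_{j\le N}\Delta_{j+s}^Wh_j:N\in\NN\Big)\Big\|_{\ell^p}
\lesssim_p\Lambda\Big\|\Big(\sum_j|h_j|^2\Big)^{1/2}\Big\|_{\ell^p}.
\end{equation}
Together with \eqref{eq:square}, this proves the first bound in \eqref{eq:AB}.

For the second bound we work in the setting of Section \ref{sec:l2}, with
$\|f\|_{\ell^2}=1$. For $R\le R_j$ put
$u_j^{R,s}=\Delta_{j+s}\cT_RS_{[2^j,2^{j+1}]}\mathbf f$, and set $u_j^{R,s}=0$
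otherwise. Write $\|u\|^2=\sum_x\|u(x)\|^2_{L^2(Y)}$. By Lemma
\ref{lem:approx}, $D_jf$ equals $\sum_{R,s}(u_j^{R,s})^\natural$ up to an error
$O(R_j^{-c_0})$ in $\ell^2$. These errors are negligible for $j\ge8^n$. Lemmas
\ref{lem:haar} and \ref{lem:multi}, with \eqref{eq:piece} and \eqref{eq:E2},
give
\begin{equation}\label{eq:us}
\Big(\sum_j\|u_j^{R,s}\|^2\Big)^{1/2}
+\Lambda^{-1}\Big\|\cV\Big(\sum_{8^n\le j\le N}(u_j^{R,s})^\natural\Big)\Big\|_{\ell^2}
\lesssim R^{-\kappa/10}2^{-\delta|s|}.
\end{equation}
By \eqref{eq:us}, \eqref{eq:diag} and \eqref{eq:stein}, the terms with $R>2^n$
contribute $O(n2^{-\kappa n/10}\Lambda)$ to $\cV(\mathcal B_nf)$.

If $R\le2^n$, then $u=u_j^{R,s}$ is constant on boxes of level $j'$, and its
values are periodic modulo $W$. Each residue class modulo $W$ occupies a
proportion $W^{-d}(1+O(W2^{-j'}))$ of such a box. Hence for $i\ge j'$ and
$j\ge8^n$
\[
\|E_i^W(u^\natural)-(E_iu)^\natural\|_{\ell^2}
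\lesssim W2^{-j'}\|u\|\le2^{-j/4}\|u\|.
\]
It follows that $(1-Q_j)u^\natural=\one_{|s|>n}u^\natural$, up to an error
$O(2^{-j/4}\|u\|)$ in $\ell^2$. By \eqref{eq:us}, these terms contribute
$O(2^{-\delta n}\Lambda)$. This proves \eqref{eq:AB}. \qed

\section{Proof of Proposition \ref{prop:sharp}}\label{sec:8}

We return to a general mapping $\cP\ne0$, of exact degree $h$. There is $L>1$
such that, for all large $t$, at least half of the points $y\in\BB_t$ satisfy
$L^{-1}t^h\le|\cP(y)|\le Lt^h$. Take $n$ values of $t$ in geometric progression
with ratio $L^3$. The corresponding annuli are disjoint, and their union $F$
has at most $C_*^n$ points, where $C_*$ depends on $\cP$. Since
$M_t^{\cP}\delta_0\to0$ pointwise, the function $v=V_r(M_t^{\cP}\delta_0)$
dominates $\sup_tM_t^{\cP}\delta_0$. Hence $\sum_Fv\ge n/2$.

By H\"older's inequality, $\|v\|_{\ell^p}\ge\frac n2C_*^{-n(p-1)/p}$. The
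choice $n=\lceil(p-1)^{-1}\rceil$ gives the first assertion. Next take
$f=C_*^n\delta_0$. Since $\Phi(u)\ge u-1$, the left-hand side of \eqref{eq:A}
is at least $C_*^n(n/(2\Lambda)-1)$. This gives the last assertion.

For the dependence on $r$, suppose that $\cP_1\ne0$, and let
$m_t(\theta)=|\BB_t|^{-1}\sum_{y\in\BB_t}e(\theta\cP_1(y))$. For fixed $t$ we
have $m_t(\theta)\to1$ as $\theta\to0$. For irrational $\theta$, Weyl's theorem
gives $m_t(\theta)\to0$ as $t\to\infty$. So we can choose
$t_0,\theta_1,t_1,\dots,\theta_n,t_n$ successively in such a way that
$|m_{t_j}(\theta_i)-\one_{i>j}|\le n^{-3}$ for all $i,j$.

Let $S_1$ be the rotation of $(\RR/\ZZ)^n$ by $(\theta_1,\dots,\theta_n)$, let
the other $S_j$ be the identity, and let $f(x)=\sum_ie(x_i)$. Then
$\|f\|_p\lesssim_p\sqrt n$, and the ergodic average at time $t_j$ is
$\sum_{i>j}e(x_i)+O(n^{-2})$. For $n$ bounded, centred, nondegenerate,
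independent and identically distributed random variables, the partial sums have
$V_2^2\gtrsim n\log\log n$ with probability tending to one \cite{Qi,LL}. For
$n=\lceil e^{1/(r-2)}\rceil$ we have $V_2\lesssim V_r$ on sequences of length
$n+1$, and $\log\log n\simeq\Lambda_r^2$ when $r$ is close to $2$. By
transference, the best constant on $\ell^p(\ZZ^{d_0})$ is
$\gtrsim_p\Lambda_r$. For the other $r$ we have $\Lambda_r\simeq1$, and the
case $n=1$ suffices. \qed

\end{document}
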